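\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Hilbert Functions of General Subspace Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\Sl}{{\mathcal S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\begin{abstract}
Let $I$ be the vanishing ideal of $m$ general subspaces of an
$n$-dimensional vector space. A formula of Derksen gives the Hilbert
function of $I$ in degrees at least $m$. Carlini, Catalisano and Geramita
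conjectured that, for subspaces which meet pairwise in the origin, the same
formula truncated at zero holds in every degree. For lines in projective
space this is the Hartshorne--Hirschowitz theorem. We prove the conjecture,
for every $m$ and in every degree, whenever the subspaces have dimension at
most $n/C$, where $C$ is an absolute constant. A shorter argument treats
dimension at most $(n/6)^{1/3}$, and includes planes in $\PP^N$ for
$N\geq161$. In both ranges we obtain the Hilbert series and the regularity
of $I$. We close with an application to Generalized Principal Component
Analysis.
\end{abstract}
\maketitle

\section{Introduction}
Let $V$ be a vector space of dimension $n$ over an algebraically closed
field $K$ of characteristic $0$. Let $V_1,\dots,V_m$ be general subspaces
of dimensions $n_1,\dots,n_m\geq1$, and let $I\subseteq K[V]$ be the ideal
of their union. We want to know the Hilbert function $h_I(d)=\dim I_d$.
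Derksen \cite{D} computed it for $d\geq m$. When $m$ is large, however, the
first equations of the arrangement appear far below degree $m$.

Assume that $n_i+n_j\leq n$ for $i\neq j$, so that the subspaces are
disjoint in $\PP(V)$. Carlini, Catalisano and Geramita \cite{CCG1}
conjectured that
\begin{equation}\label{eqconj}
h_I(d)=\max\Big\{0,\ \binom{n+d-1}{d}-\sum_{i=1}^m\binom{n_i+d-1}{d}\Big\}
\quad\mbox{for all }d\geq0.
\end{equation}
For $n_i\leq2$ this follows from the theorem of Hartshorne and Hirschowitz
\cite{HH}. It is also known for lines together with one plane \cite{CCG1}
or a few planes \cite{Ba}, and degree $2$ is treated in \cite{CCG2}.
Already the case of many planes has been open (see \cite{AC,HHT}). The
stationarity lemma of Blomenhofer and Casarotti \cite{BC1,BC2} applies in
all dimensions, but in each degree it leaves a range of values of $m$
undecided. For bounds on the regularity of $I$, see \cite{DS,CT,HHT}.

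We prove (\ref{eqconj}) when $n\geq Ck$, where $k=\max n_i$ and $C$ is an
absolute constant (Theorem~\ref{thmlinear}). There is no restriction on $m$
or $d$, and the dimensions $n_i$ may differ. Disjointness of $k$-dimensional
subspaces requires $n\geq2k$, so the hypothesis has the right order of
magnitude. Our constant, $C=10^{22}$, has not been optimized. For small $k$
the condition $n\geq6k^3$ of Theorem~\ref{thmcubic} is better. We do not
prove the whole conjecture: the values of $n$ below these two bounds are
not covered. The theorems determine the Hilbert series and the regularity
of $I$ (Corollaries~\ref{corseries} and~\ref{correg}).

The proof has two parts. When there are very many subspaces, we combine the
stationarity lemma with the sundials of \cite{HH,CCG1} and a theorem of Rado
(Section~\ref{secabs}). A combination of stationarity and specialization was
used for Segre--Veronese varieties in \cite{ABGO}. This part says nothing
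when $d$ is small and $k$ is proportional to $n$. There we use the Horace
method of Hirschowitz \cite{Hi}. Its difficulty is that moving one subspace
into a hyperplane changes the number of conditions on the hyperplane by a
large amount, whereas an exact number is needed. The main new tool is a
degeneration in which this number can be adjusted in steps of one,
independently for a long sequence of hyperplanes
(Proposition~\ref{propvalve}).

The Hilbert function in \cite{D} was motivated by Generalized Principal
Component Analysis \cite{VMS}. We return to this in the last section.

\section{Hilbert functions and symmetric powers}
The space $K[V]_d$ is dual to the symmetric power $S^dV$, and $I_d$ is the
annihilator of $S^dV_1+\cdots+S^dV_m$. So (\ref{eqconj}) says that this sum
is direct or is all of $S^dV$. For real $x\geq0$ put
$$
N_d(x)=\frac{x(x+1)\cdots(x+d-1)}{d!}=\prod_{j=1}^d\Big(1+\frac{x-1}{j}\Big).
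$$
Thus $\dim S^dK^k=N_d(k)$. The next lemma is immediate from this product
and from $(d/\mathrm e)^d\leq d!\leq d^d$.
\begin{lemma}\label{lemN}
Let $d\geq1$, $k\geq1$ and $x>0$.
\begin{enumerate}
\item $N_d(k)-N_d(k-1)=N_{d-1}(k)=\frac{d}{k+d-1}N_d(k)$.
\item $(x/d)^d\leq N_d(x)\leq(\mathrm e(x+d)/d)^d$.
\item For $\lambda\geq1$ the quotient $N_d(\lambda x)/N_d(x)$ is
nondecreasing in $x$. It is at least $\lambda$, and it is at least
$(\lambda/2)^d$ if $x\geq d$.
\end{enumerate}
\end{lemma}
General subspaces are transversal in the sense of \cite{D}. If
$n_i+n_j\leq n$ for $i\neq j$, the formula of \cite[\S4]{D} reads
$h_I(d)=N_d(n)-\sum_iN_d(n_i)$ for all $d\geq m$. Only finitely many degrees
remain, so we may prove (\ref{eqconj}) one degree at a time.

\section{Subspace arrangements and lists of conditions}
Our induction needs a wider class of problems. Let $z_1,\dots,z_w$ be the
standard basis of $K^w$. We view $S^dK^w$ as the space of forms of degree
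$d$ in these variables.

A {\it frame\/} consists of a connected algebraic group $H$, an irreducible
representation $M$ of $H$, and a nonzero vector $u\in M$. We write
$r=\dim M$. The trivial frame has $M=K$. The space
$$
W=M\otimes S^dV
$$
is an irreducible representation of $G=H\times\GL(V)$.
\begin{definition}
A {\it condition\/} of degree $d$ and {\it width\/} $w\leq n$ is a subspace
$A\subseteq S^dK^w$. Its {\it size\/} is $\dim A$. It is {\it full\/} if
$A=S^dK^w$. A {\it placement\/} of $A$ is a subspace
$hu\otimes\iota(A)\subseteq W$, where $h\in H$ and $\iota:K^w\to V$ is
linear and injective.

The {\it size\/} of a finite list of conditions is the sum of the sizes of
its members. Its {\it rank\/} is the dimension of the sum of general
placements of its members. A list is {\it square\/} if its size is
$\dim W$, and {\it good\/} if its size and rank both equal $\dim W$.
\end{definition}
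The placements of a condition form one $G$-orbit. A square list is good as
soon as some choice of placements spans $W$. We discard conditions of size
$0$.
\begin{lemma}\label{lemsquare}
To prove {\rm(\ref{eqconj})} in degree $d$ for subspaces of dimension at
most $k$, it suffices to show, for the trivial frame, that a square list is
good if all its widths are at most $k$ and at most one member is not full.
\end{lemma}
\begin{proof}
Start with the list of the $S^dK^{n_i}$. If its size is too small, add full
conditions of width $1$. If its size is too large, delete some members and
replace one member by a subspace.
\end{proof}
\begin{lemma}\label{lemlow}
Every square list of degree $0$ or $1$ is good.
\end{lemma}
\begin{proof}
Any $r$ general vectors of the orbit $Hu$ form a basis of $M$. This settles
degree $0$. In degree $1$, run through a basis of $V$ cyclically, $r$ times,
and give each condition $A$ the next $\dim A$ basis vectors. Choose $\iota$
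so that $\iota(A)$ is their span. Each basis vector $v$ is given to $r$
different conditions, so for general choices of the elements $h$ the
placements span $M\otimes v$.
\end{proof}
Let $A_1,\dots,A_s$ be conditions. A condition $Z\subseteq S^dK^w$ is a
{\it limit\/} of them if it lies in the closure, in the Grassmannian, of the
set of {\it direct\/} sums $\iota_1(A_1)\oplus\cdots\oplus\iota_s(A_s)$,
where the $\iota_j$ are injections into $K^w$. A limit of limits is a limit.
The initial space of a limit with respect to a weight on the variables is
again a limit. Since spanning is an open condition, we have the following.
\begin{lemma}\label{lemlimit}
If a list becomes good when a sublist is replaced by one of its limits,
then it is good.
\end{lemma}

\section{Main results}
Let $V_1,\dots,V_m\subseteq V$ be general nonzero subspaces of dimension at
most $k$. The number $m$ is arbitrary.
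\begin{theorem}\label{thmlinear}
If $n\geq10^{22}k$, then
$$
h_I(d)=\max\Big\{0,\ N_d(n)-\sum_{i=1}^mN_d(n_i)\Big\}\quad\mbox{for all }d\geq0.
$$
\end{theorem}
\begin{theorem}\label{thmcubic}
The same formula holds if $k\geq2$ and $n\geq6k^3$.
\end{theorem}
The proofs are in Sections~\ref{secabs}--\ref{secind}. In the two
corollaries we assume the hypothesis of one of these theorems. The first is
a restatement.
\begin{corollary}\label{corseries}
The Hilbert series of $I$ is obtained from
$$
\frac1{(1-t)^n}-\sum_{i=1}^m\frac1{(1-t)^{n_i}}
$$
by deleting the terms with negative coefficients.
\end{corollary}
\begin{corollary}\label{correg}
If $m\geq2$, then
$$
\reg(I)=1+\min\Big\{d\geq0\ \Big|\ N_d(n)\geq\sum_iN_d(n_i)\Big\}.
$$
\end{corollary}
\begin{proof}
Let $X\subseteq\PP(V)$ be the disjoint union of the $\PP(V_i)$, with ideal
sheaf ${\mathcal I}$. The structure sheaves of $X$ and $\PP(V)$ are
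$0$-regular, so $H^j({\mathcal I}(d+1-j))=0$ for $j\geq2$ and $d\geq0$. The
group $H^1({\mathcal I}(d))$ is the cokernel of
$K[V]_d\to\bigoplus_iK[V_i]_d$. By the theorems it vanishes exactly when
$N_d(n)\geq\sum_iN_d(n_i)$. This fails for $d=0$. Since $I$ is saturated,
the formula follows.
\end{proof}

\section{Examples}
\begin{example}
Take $m=10000$ general planes in $\PP^{161}$, so $n=162$ and $k=3$. We have
$N_2(162)=13203$ and $N_3(162)=721764$. By Theorem~\ref{thmcubic},
$$
h_I(2)=0,\qquad h_I(3)=621764,\qquad \reg(I)=4.
$$
The formula of \cite{D} begins in degree $10000$.
\end{example}
\begin{example}
Let $n=10^{22}k$, and take $m=10^{50}$ general subspaces of dimension $k$.
The quotient $N_d(n)/N_d(k)$ is at most $10^{44}$ for $d=2$ and at least
$10^{66}/6$ for $d=3$. So $I$ begins in degree $3$ and has regularity $4$,
for every $k$. As $k$ grows, the number of subspaces stays fixed while the
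size $N_3(k)$ of each condition tends to infinity. This is the situation
that Section~\ref{secabs} cannot handle.
\end{example}
\begin{example}\label{exsegre}
Disjointness alone does not imply (\ref{eqconj}). Take independent vectors
$x_1,\dots,x_k,y_1,\dots,y_k$. For $j=0,\dots,d$ let $V_j$ be spanned by the
$x_a+jy_a$, and let $V_\infty$ be spanned by the $y_a$. These $d+2$
subspaces meet pairwise in $0$. For every form $f$ of degree $d$ in $k$
variables, the $d$-th finite difference in $j$ gives
\begin{equation}\label{eqsegre}
\sum_{j=0}^d(-1)^{d-j}\binom djf(x+jy)=d!\,f(y).
\end{equation}
So the sum of the $S^dV_j$ is not direct, however large $n$ is. By the
Vandermonde determinant, any $d+1$ of the $d+2$ forms in (\ref{eqsegre}) are
independent if $f\neq0$. We will deform this relation in
Section~\ref{secvalve}.
\end{example}

\section{Lists with many members}\label{secabs}
We say that a condition $T$ {\it dominates\/} a condition $A$ if
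$\iota(A)\subseteq T$ for some linear injection $\iota$ of the spaces of
variables. The next lemma is a variant of the stationarity lemma of
\cite{BC1,BC2}, which goes back to \AA dlandsvik \cite{Ad} and Nenashev
\cite{Ne}.
\begin{lemma}\label{lemstat}
Suppose that a condition $T$ of size $\tau$ dominates every member of a list
of size $s$.
\begin{enumerate}
\item If $s\leq\dim W-\tau^2$, then the list has rank $s$.
\item The rank is always at least $\min\{\dim W,\ s-\tau^2\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix placements of $T$ and of the members, and write $T_0$ for the first.
For $g=(g_1,g_2,\dots)$ with $g_j\in G$, let $U(g)$ be the sum of the
translates of the members. Let $\kappa$ be the dimension of $T_0\cap U(g)$
for general $g$.

The vectors that lie in $U(g)$ for general $g$ form a $G$-stable subspace.
If it is nonzero, it is $W$. Hence $\kappa=\tau$ if and only if the list has
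rank $\dim W$. If $\kappa=0$, the rank equals the size, because any one
member can be placed inside $T_0$.

Suppose that $0<\kappa<\tau$. By the previous paragraph the rational map
$g\mapsto T_0\cap U(g)$ is not constant. So for some $j$, two general values
of $g_j$ give different spaces $X\neq X'$ of dimension $\kappa$. If we
repeat the $j$-th member, the new intersection contains $X+X'$, and $\kappa$
increases. If we delete it, the new intersection lies in $X\cap X'$, and
$\kappa$ decreases.

If the rank is less than $s$, then $\kappa>0$, and fewer than $\tau$
repetitions produce a list of rank $\dim W$. So $s+\tau^2>\dim W$, which
proves (1). If the rank is less than $\dim W$, then $\kappa<\tau$, and fewer
than $\tau$ deletions produce a list whose rank equals its size. This proves
(2).
\end{proof}
Let $d\geq2$ and $k,k'\geq1$. Write $K^{k+k'+1}=(U+U')\oplus E$, where $U$
and $U'$ have dimensions $k$ and $k'$ and meet in a line $Kp$. Then
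$\dim E=2$. Put
$$
Y(k,k')=S^dU+S^dU',\qquad Y^+(k,k')=Y(k,k')\oplus p^{d-1}E.
$$
Their sizes are $N_d(k)+N_d(k')-1$ and $N_d(k)+N_d(k')+1$. For
$0\neq v\in E$, move $U'$ by replacing its basis vector $p$ with
$p+\zeta v$, and let $\zeta\to0$. This shows that
$Y(k,k')\oplus Kp^{d-1}v$ is a limit of $S^dK^k$ and $S^dK^{k'}$. It is the
sundial degeneration of \cite{HH,CCG1}.

We use Rado's theorem \cite{Ra} in the following form. Let $U$ and
$E_1,\dots,E_h$ be subspaces of a vector space, and suppose that
$\dim(U+\sum_{i\in J}E_i)\geq\dim U+|J|$ for all $J\subseteq\{1,\dots,h\}$.
Then there are vectors $v_i\in E_i$ that are independent modulo $U$.
\begin{proposition}\label{propabs}
Let $d\geq2$. Suppose that $T$, of size $\tau$, dominates $Y^+(k,k)$ and
every member of a square list. If the list has at least $6\tau^2$ full
members of width at most $k$, then it is good.
\end{proposition}
\begin{proof}
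Form $h=3\tau^2$ pairs from these full members. Let $Y_i\subseteq Y_i^+$ be
the two conditions attached to the $i$-th pair. Both are dominated by $T$.
For $J\subseteq\{1,\dots,h\}$ let $\LL_J$ be the list in which the $i$-th
pair is replaced by $Y_i^+$ for $i\in J$, and by $Y_i$ for $i\notin J$. Its
size is $\dim W-h+2|J|$.

If $|J|\leq\tau^2$, the rank of $\LL_J$ equals its size, by
Lemma~\ref{lemstat}(1). If $|J|\geq\tau^2$, its rank is at least
$\dim W-h+|J|$, by Lemma~\ref{lemstat}(2). Place the $Y_i^+$ and the
unpaired members generally. Apply Rado's theorem to the sum $U$ of the
members of $\LL_\emptyset$, which has codimension $h$, and to the placed
copies $E_i$ of $p^{d-1}E$. We find that $W$ is spanned if each $Y_i$ is
enlarged by one suitable vector of $E_i$. Now use Lemma~\ref{lemlimit}.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thmcubic}]
By Lemma~\ref{lemlow} we may assume $d\geq2$. Put $N=N_d(k)\geq3$. We have
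$$
\frac{N_d(n)}{N^3}=\prod_{j=1}^d\frac{1+(n-1)/j}{(1+(k-1)/j)^3}.
$$
The first factor is at least $6$. The second is $4(n+1)/(k+1)^3>7$. The
others are at least $1$, because $(1+(k-1)/j)^3\leq1+(k^3-1)/j$ by
convexity. So a list as in Lemma~\ref{lemsquare} has at least
$42N^2-1\geq6(2N+1)^2$ full members. Apply Proposition~\ref{propabs} with
$T=Y^+(k,k)$.
\end{proof}

\section{Adjustable limits}\label{secvalve}
In this section $1\leq d\leq L$, and $P=1000$. We first show that small
full conditions can be merged into one that contains $S^dK^L$.
\begin{lemma}\label{lemcover}
Suppose that $1\leq k_j\leq L$ and $\sum_jN_d(k_j)\geq88^dN_d(L)$. Then there
are subspaces $U_j\subseteq K^L$ of dimensions $k_j$ with
$\sum_jS^dU_j=S^dK^L$.
\end{lemma}
\begin{proof}
For $k\geq d$ let $h(k)$ be the largest power of $2$ that is at most $k/d$.
For $k<d$ put $h(k)=1$. Lemma~\ref{lemN}(2) gives
$N_d(k)\leq(11h(k))^d$, so $\sum_jh(k_j)^d\geq8^dN_d(L)$.

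Identify monomials with nondecreasing sequences in $\{1,\dots,L\}^d$. Put
$h=h(L)$, and cover $\{1,\dots,L\}$ by $2d$ consecutive intervals of length
$h$. The nondecreasing sequences lie in $N_d(2d)\leq8^d$ cubes that are
products of these intervals. The cubes contain at most
$(8h)^d\leq8^dN_d(L)$ lattice points in all.

Go through the indices $j$ with $k_j\geq d$ in order of nonincreasing
$h(k_j)$. As long as unused points remain, give $j$ an unused dyadic subcube
of side $h(k_j)$. The monomials in this subcube involve at most
$dh(k_j)\leq k_j$ variables, so they lie in $S^dU_j$ for a suitable $U_j$.
The number of monomials left over is at most the number of indices with
$k_j<d$. Since $d$-th powers span $S^dK^L$, each of these remaining $U_j$
can be chosen to enlarge the sum, until the sum is everything.
\end{proof}
\begin{lemma}\label{lemhelper}
Take a list of full conditions of width at most $L$ whose size lies between
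$88^dN_d(L)$ and $89^dN_d(L)$. It has a limit $Z$, spanned by monomials, with
$S^dK^L\subseteq Z\subseteq S^dK^{250L}$.
\end{lemma}
\begin{proof}
Put $w=250L$. We claim that if $X\subseteq S^dK^w$ has dimension less than
$N_d(w-k+1)$, then $X\cap S^dU=0$ for a general $U\subseteq K^w$ of dimension
$k$. The closure of the $\GL_w$-orbit of $X$ contains a Borel-fixed space
$X_0$. This space is spanned by monomials, and is closed under replacing a
variable by one of smaller index \cite[\S15.9]{E}. If it contained a
monomial in the last $k$ variables, it would contain $S^dK^{w-k+1}$. So it
contains none, and the claim follows by semicontinuity.

By Lemma~\ref{lemN}(3) we have $89^dN_d(L)<N_d(249L)$. So general images of
our conditions in $S^dK^w$ have a direct sum. Let them tend to the spaces
$S^dU_j$ of Lemma~\ref{lemcover}. We obtain a limit that contains $S^dK^L$.
Its initial space for a general weight is the required $Z$.
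\end{proof}
If $Z$ is spanned by monomials, let $c_j(Z)$ be the number of its monomials
whose variable of largest index is $z_j$.
\begin{proposition}\label{propvalve}
Every list of full conditions of width at most $L$ and of size at least
$N_d(PL)$ has a sublist with the following property. For each choice of
integers
$$
0\leq b_a\leq N_{d-1}(a)\qquad(1\leq a\leq L)
$$
the sublist has a limit $Z\subseteq S^dK^{PL}$, spanned by monomials, with
$$
c_{Pa}(Z)=b_a,\qquad c_{Pa-1}(Z)=N_{d-1}(a)-b_a\qquad(1\leq a\leq L).
$$
The other numbers $c_j(Z)$ do not depend on $b_1,\dots,b_L$.
\end{proposition}
We call $Z$ a {\it valve}, and the $b_a$ its {\it settings}.
\begin{proof}
We have $(d+2)89^dN_d(L)\leq500^dN_d(L)\leq N_d(PL)$. So we can select
$d+2$ disjoint sublists to which Lemma~\ref{lemhelper} applies. Let
$Z_0,\dots,Z_d,Z_\infty\subseteq S^dK^w$ be the resulting limits, where
$w=250L$. Let $\Delta$ be the set of exponents $\beta$ such that $z^\beta$
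lies in all of them. It contains the exponents of all monomials of degree
$d$ in $z_1,\dots,z_L$.

Take $4w=PL$ variables $x_a,y_a,\xi_a,\eta_a$, $1\leq a\leq w$. Substitute
$$
z=x+\zeta\xi\mbox{ in }Z_0,\qquad z=x+jy\mbox{ in }Z_j\ (1\leq j\leq d),
\qquad z=y+\zeta\eta\mbox{ in }Z_\infty.
$$
Let $Y\subseteq K[x,y]_d$ be the sum of the images for $\zeta=0$. Give $x_a$
and $y_a$ the $a$-th unit vector as multidegree. By Example~\ref{exsegre},
there is one relation among the images in multidegree $\beta$ if
$\beta\in\Delta$, and none otherwise. Hence
$\dim Y=\sum_j\dim Z_j-|\Delta|$. For $\zeta\neq0$, form the same linear
combination as in (\ref{eqsegre}), divide by $\zeta$ and let $\zeta\to0$.
The result is
$$
f_\beta=\sum_{a:\,\beta_a>0}\beta_a\Big((-1)^d\xi_a\frac{x^\beta}{x_a}
-d!\,\eta_a\frac{y^\beta}{y_a}\Big).
$$
The $f_\beta$ have no monomials in common with each other or with $Y$. By
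counting dimensions, the sum of the images is direct for general $\zeta$,
and it tends to $Y\oplus\langle f_\beta\mid\beta\in\Delta\rangle$.

Put $\omega_a=(d+1)^a$ and $\Theta=2(d+1)^{w+1}$. Choose numbers
$\theta_a\in\frac12+{\mathbb Z}$ with $0<\theta_a<\Theta$, and give the
variables the weights
$$
x_a:\ \omega_a,\qquad y_a:\ 0,\qquad \xi_a:\ \omega_a+\Theta a,\qquad
\eta_a:\ \theta_a+\Theta a.
$$
Let $Z$ be the initial space of the limit, taking terms of highest weight.
Distinct monomials of degree at most $d$ in $x$ have distinct weights. So
the initial space of $Y$ is spanned by monomials, and it does not depend on
the $\theta_a$. Let $a$ be the largest index with $\beta_a>0$. The initial
monomial of $f_\beta$ is
$$
\xi_ax^\beta/x_a\quad\mbox{if }\omega\cdot\beta>\theta_a,\qquad\qquad
\eta_ay^\beta/y_a\quad\mbox{if }\omega\cdot\beta<\theta_a.
$$
For $a\leq L$ there are $N_{d-1}(a)$ exponents $\beta\in\Delta$ with largest
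index $a$, and their weights $\omega\cdot\beta$ are distinct. Choose
$\theta_a$ so that exactly $b_a$ of them exceed it. For $a>L$ take
$\theta_a=\frac12$. Finally, number the variables so that
$$
(z_{Pa},z_{Pa-1},z_{Pa-2},z_{Pa-3})=(\xi_a,\eta_a,x_a,y_a)\qquad(1\leq a\leq L),
$$
and number the remaining ones in any fixed way.
\end{proof}

\section{Induction on the degree}\label{secind}
To {\it cut\/} a condition $A\subseteq S^dK^w$ is to form its {\it trace\/}
$A\cap S^dK^{w-1}$ and its {\it residue\/} $\partial A\subseteq S^{d-1}K^w$,
where $\partial=\partial/\partial z_w$. Their sizes add up to the size of
$A$. The trace and the residue of a full condition are full. If a monomial
condition $Z$ is repeatedly replaced by its trace, then the cut at $z_j$ has
a residue of size $c_j(Z)$.

Write $V=V'\oplus V''$, and put
$$
S_a=M\otimes S^aV'\otimes S^{d-a}V'',\qquad W_a=W/(S_0+\cdots+S_{a-1}).
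$$
We regard $S_a$ as the space of a problem of degree $d-a$ in $V''$. Its
frame is $M\otimes S^aV'$, with the group $H\times\GL(V')$ and the vector
$u\otimes p^a$, where $0\neq p\in V'$.

A {\it slicing\/} of a list $\LL_0$ of degree $d$ is obtained as follows.
For $a=0,\dots,d-1$, we may first replace some full members of $\LL_a$ by a
limit. Then we cut some members. Their traces, together with the uncut
members, form a list $\Sl_a$. Their residues form $\LL_{a+1}$. At the end we
put $\Sl_d=\LL_d$. All widths must be at most $\dim V''$. The following is
our version of the Horace method.
\begin{lemma}\label{lemhorace}
If $\Sl_a$ is good in $S_a$ for every $a$, then $\LL_0$ is good.
\end{lemma}
\begin{proof}
For $0\neq p\in V'$ put $V_p=Kp\oplus V''$, and let $\partial_p$ be the
derivative with respect to $p$ on the symmetric algebra of $V_p$. The map
$\partial_p^a$ identifies $S^dV_p$, modulo terms of degree less than $a$ in
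$p$, with $S^{d-a}V_p$. Let $j_{a,p}$ be its inverse. An {\it
$a$-placement\/} of $A\subseteq S^{d-a}K^w$ is a subspace
$$
hu\otimes j_{a,p}(\iota(A))\subseteq W_a,
$$
where $\iota:K^w\to V_p$ is injective and $\iota(K^{w-1})\subseteq V''$. The
triples $(h,p,\iota)$ form an irreducible variety. We show by descending
induction that general $a$-placements of $\LL_a$ span $W_a$. For $a=d$ this
is the hypothesis on $\Sl_d$, and for $a=0$ it proves the lemma.

Every subspace of $V_p$ meets $V''$ in codimension at most $1$. So any
injection into $V_p$ gives an $a$-placement of a full condition, and the
replacement by a limit is allowed, as in Lemma~\ref{lemlimit}.

Choose general triples for the cut members, and general triples with
$\iota(K^w)\subseteq V''$ for the uncut members. The kernel of
$W_a\to W_{a+1}$ is $S_a$. Our subspaces contain general placements of
$\Sl_a$, so their sum contains $S_a$. For a cut member $A$ we have
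$\iota(z_w)\notin V''$, and hence
$\partial_p\,\iota(A)=\iota(\partial A)$. So the image of its $a$-placement
in $W_{a+1}$ is a general $(a+1)$-placement of $\partial A$. These images
span $W_{a+1}$ by induction.
\end{proof}
Next we control the widths under repeated cutting. Consider a list of full
conditions of degree $d\geq2$, with widths $w_j$ and largest width $k\geq2$.
Put
$$
\mu_y=\sum_j\min\Big\{1,\frac{N_d(w_j)}{N_d(y)}\Big\},\qquad\mu=\mu_{k-1}.
$$
The number $\mu_y$ is nonincreasing in $y$.
\begin{lemma}\label{lemmu}
Let $\Omega$ be the size of this list. Replace some members by their traces,
choosing them in order of nonincreasing width. Suppose that the residues
have total size $\rho\leq\frac12\cdot\frac{d}{k+d-1}\Omega$, and that the new
largest width $k'$ is at least $2$. Then $\mu$ does not decrease.
\end{lemma}
\begin{proof}
We mark the new quantities with a prime. If all cut members had width at
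least $k'$, then $\mu'=\mu'_{k'-1}=\mu_{k'-1}\geq\mu$.

Otherwise every member of width at least $k'$ was cut, and so $k'=k-1$. The
members that now have width $k-1$ had width $k$, and each of them had a
residue of size $N_{d-1}(k)\geq N_d(k-1)-N_d(k-2)$. Therefore
$$
N_d(k-2)\,\mu'\geq\Omega-2\rho\geq\frac{k-2}{k+d-2}\,\Omega
=\frac{N_d(k-2)}{N_d(k-1)}\,\Omega\geq N_d(k-2)\,\mu.\qedhere
$$
\end{proof}
From now on we put
$$
\eps=10^{-4},\qquad q=10^{18},\qquad \nu=n/q.
$$
We will lower $n$ in steps of $q$. Lemma~\ref{lemN}(3) gives
$N_d(n)\geq(q/4)^dN_d(2\nu)$ for $1\leq d\leq\nu$. In this range, therefore,
\begin{equation}\label{eqsmall}
\begin{array}{c}
\mbox{at most $(P+2)r$ conditions of width at most $2\nu$}\\
\mbox{have total size at most $2^{-d-2}\,rN_d(n)$.}
\end{array}
\end{equation}
The next lemma says where the induction may stop.
\begin{lemma}\label{lemstop}
Let $\nu\geq10^4$, $d\geq2$, and let $t\geq0$ be an integer with $r\geq q^t$
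and $t+d\geq\eps\nu/4$. A square list is good if all its widths are at most
$2\nu$, and full members of width at most $4\eps\nu$ make up at least half
of its size.
\end{lemma}
\begin{proof}
Put $w=\lfloor2\nu\rfloor$ and $T=S^dK^w$. There are at least
$\frac12rN_d(n)/N_d(w)$ full members of width at most $4\eps\nu$. By
Proposition~\ref{propabs} it suffices to show that
$rN_d(n)\geq12N_d(w)^3$.

Suppose that $d\leq\nu$, and put $D=t+d$. By Lemma~\ref{lemN}(2),
$$
N_d(w)\leq N_D(w)\leq\big(\mathrm e(1+8/\eps)\big)^D\leq(2.2\cdot10^5)^D,
\qquad rN_d(n)\geq q^t(n/d)^d\geq q^D.
$$
This is enough, since $q\geq12(2.2\cdot10^5)^3$. The case $d>\nu$ follows
from the case $d=\lfloor\nu\rfloor$. Indeed, for $j>\nu$ we have
$x=(w-1)/j<2$, and so $(1+x)^3\leq1+13x\leq1+(n-1)/j$.
\end{proof}
\begin{definition}\label{defadm}
Consider a square list whose members are labelled {\it ordinary\/} or {\it
special}. It is {\it admissible of depth\/} $t\geq0$ if
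\begin{enumerate}
\item $r\geq q^t$ and $t+d\leq\eps\nu/2$;
\item the ordinary members are full, of width at most
$(1+2^{-d})(\eps\nu+2t)$;
\item there are at most $r$ special members, of width at most $\nu+t$.
\end{enumerate}
\end{definition}
The bounds on the widths are allowed to deteriorate with $t$. The growth of
$r$ pays for this in Lemma~\ref{lemstop}.
\begin{proposition}\label{propadm}
Every admissible list is good.
\end{proposition}
\begin{proof}
We use induction on $d$, for all frames and all $n$ and $t$. By
Lemma~\ref{lemlow} we may assume $d\geq2$. Then $\nu\geq4\cdot10^4$, and the
ordinary widths are at most $4\eps\nu$. If $t+d\geq\eps\nu/4$, we are done
by (\ref{eqsmall}) and Lemma~\ref{lemstop}. So assume $t+d<\eps\nu/4$.

Put $s_i=n-qi$ and $\nu_i=\nu-i$. Let $\ell\geq1$ be the least integer with
$t+d\geq\eps\nu_\ell/4$. For $0\leq i\leq\ell$ we have
\begin{equation}\label{eqrange}
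t+d\leq\eps\nu_i/2,\qquad\nu_i\geq4\cdot10^4.
\end{equation}

\medskip\noindent{\bf Step 1: the valves.}
Put $L=\lfloor\nu/P\rfloor-1$. Use Proposition~\ref{propvalve} $P$ times to
replace disjoint sets of ordinary members by valves
$Z^{(0)},\dots,Z^{(P-1)}$ of width $PL$. Label the valves special. By
(\ref{eqsmall}), the ordinary members have size at least $N_d(PL)$ each
time. Call the new list $\TT_0$. It suffices to show that $\TT_0$ is good
for one choice of the settings.

We will construct square lists $\TT_i$ in $M\otimes S^dK^{s_i}$ for
$i\leq\ell$, such that
\begin{itemize}
\item[(a)] $\TT_i$ has at most $r+P$ special members, of width at most
$\nu_i+t$;
\item[(b)] its ordinary members are full, and their largest width $k_i$
satisfies
$$
k_i\leq1+(1+2^{1-d})(\eps\nu_i+2t).
$$
\end{itemize}
Both statements hold for $i=0$. By (\ref{eqrange}), (b) implies
$k_i\leq4\eps\nu_i$. By (\ref{eqsmall}), (a) implies that the size
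$\Omega_i$ of the ordinary members of $\TT_i$ satisfies
\begin{equation}\label{eqomega}
\Omega_i\geq(1-2^{-d-2})\,rN_d(s_i).
\end{equation}

\medskip\noindent{\bf Step 2: from $\TT_{i-1}$ to $\TT_i$.}
We cut some members of $\TT_{i-1}$ and replace them by their traces. The
residues must have total size
$$
\rho_i=r\big(N_d(s_{i-1})-N_d(s_i)\big).
$$
Cut all the original special members, and cut $Z^{(\delta)}$ if $i>\delta$.
After this, each valve has width at most $PL-i+(P-1)<\nu_i$ and at least
$PL-i>0$. So (a) holds for $\TT_i$. By (\ref{eqsmall}) in degree $d-1$, the
residues of the special members have total size at most
$rN_{d-1}(s_i)\leq\rho_i$.

Write $i-1=Pj+\delta$ with $0\leq\delta<P$. The valve $Z^{(\delta)}$ is cut
at the variable $z_{Pa}$, where
$$
a=L-j>\nu_{i-1}/P-2\geq k_{i-1}.
$$
So its residue has size $b_a$, a setting which we have not yet chosen. No
other valve is cut at a variable $z_{Pa'}$. By Proposition~\ref{propvalve},
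the sizes of the other special residues depend only on settings chosen in
earlier steps.

By Lemma~\ref{lemN}(1), (\ref{eqrange}) and (\ref{eqomega}),
\begin{equation}\label{eqrho}
\rho_i\leq qrN_{d-1}(s_{i-1})\leq\frac{d}{\nu_{i-1}}\,rN_d(s_{i-1})
\leq\frac12\cdot\frac{d}{k_{i-1}+d-1}\,\Omega_{i-1}.
\end{equation}
Cutting all ordinary members would give residues of total size at least
$\frac{d}{k_{i-1}+d-1}\Omega_{i-1}$, which exceeds $\rho_i$. Start with
$b_a=0$. Cut ordinary members in order of nonincreasing width, and stop just
before the total size of all residues would exceed $\rho_i$. The shortfall
is less than $N_{d-1}(k_{i-1})\leq N_{d-1}(a)$. Take it as the setting
$b_a$. Then $\TT_i$ is square.

\medskip\noindent{\bf Step 3: the widths.}
We check (b) for $\TT_i$, and may assume $k_i\geq2$. Put
$k^*=(1+2^{-d})(\eps\nu+2t)\geq k_0$. By (\ref{eqrho}), Lemma~\ref{lemmu}
applies to the ordinary members in each of the first $i$ steps. Their
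invariant $\mu$ is at least $\Omega_0/N_d(k^*)$ for $\TT_0$, and at most
$\Omega_i/N_d(k_i-1)$ for $\TT_i$. Using (\ref{eqomega}) for $\TT_0$, and
then Lemma~\ref{lemN}(3) twice, we get
$$
N_d(k_i-1)\leq\frac{N_d(k^*)N_d(s_i)}{(1-2^{-d-2})N_d(n)}
\leq\frac{N_d(k^*s_i/n)}{1-2^{-d-2}}
\leq N_d\Big(\frac{k^*s_i/n}{1-2^{-d-2}}\Big).
$$
Now (b) follows, because $k^*s_i/n\leq(1+2^{-d})(\eps\nu_i+2t)$ and
$1+2^{-d}\leq(1-2^{-d-2})(1+2^{1-d})$.

Steps 2 and 3 used only sizes and widths. After carrying them out for
$i=1,\dots,\ell$, set the unused settings to $0$. This fixes the valves and
all the lists $\TT_i$.

\medskip\noindent{\bf Step 4: the residues.}
Fix $i$ with $1\leq i\leq\ell$, and write $K^{s_{i-1}}=V'\oplus V''$ with
$\dim V'=q$ and $\dim V''=s_i$. Step~2 is the first stage of a slicing of
$\TT_{i-1}$, with $\Sl_0=\TT_i$. Residues and traces keep their labels. We
complete the slicing so that every $\LL_a$ with $a\geq1$ has size
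$\dim W_a$, has ordinary members of width at most $k=k_{i-1}$, and has at
most $r+P$ special members, of width at most $\nu_i+t+1$. This holds for
$a=1$.

Let $1\leq a<d$ and $d'=d-a$. Put $L'=\lfloor\nu_i/P\rfloor$, which is at
least $k$ and at least $d'$. By (\ref{eqsmall}), we may replace some
ordinary members of $\LL_a$ by one special valve $Z$ of degree $d'$ and
width $PL'\leq\nu_i$. By (\ref{eqsmall}) again, the remaining ordinary
members have size at least $\frac12\dim W_a$. For $a\leq j<d$ we have
$$
\frac{\dim S_{j+1}}{\dim S_j}=\frac{q+j}{j+1}\cdot\frac{d-j}{s_i+d-j-1}
\leq\frac{d'}{\nu_i}.
$$
Hence
$$
\dim W_{a+1}\leq\frac{d'}{\nu_i}\dim W_a
\leq\frac{d'}{k+d'-1}\cdot\frac12\dim W_a.
$$
So we can cut ordinary members until their residues fall short of
$\dim W_{a+1}$ by at most $N_{d'-1}(k)\leq N_{d'-1}(L')$. Cut $Z$ as well,
and let its setting $b_{L'}$ be the shortfall. Cut no other special member.
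Then $\Sl_a$ is square, and $\LL_{a+1}$ has the required properties. At the
end, $\Sl_d$ is square too.

Each $\Sl_a$ with $a\geq1$ is admissible of depth $t+1$. Its frame has
dimension at least $qr\geq q^{t+1}$, and $(t+1)+(d-a)\leq\eps\nu_i/2$ by
(\ref{eqrange}). Its ordinary widths are at most
$$
k_{i-1}\leq1+(1+2^{1-d})(\eps\nu_i+\eps+2t)
\leq(1+2^{-(d-a)})\big(\eps\nu_i+2(t+1)\big).
$$
It has at most $r+P+1\leq qr$ special members, of width at most
$\nu_i+t+1$. Since $\Sl_a$ has degree less than $d$, it is good.

By Lemma~\ref{lemhorace}, $\TT_{i-1}$ is good if $\TT_i$ is. Finally,
$\TT_\ell$ is good by (a), (b), (\ref{eqomega}) and Lemma~\ref{lemstop}. So
$\TT_0$ is good.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thmlinear}]
The hypothesis says that $k\leq\eps\nu$. In particular $\nu\geq10^4$. Take a
list as in Lemma~\ref{lemsquare}. By Lemma~\ref{lemlow} we may assume
$d\geq2$. If there is a member that is not full, label it special, and label
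the others ordinary. If $d\leq\eps\nu/2$, the list is admissible of depth
$0$, and Proposition~\ref{propadm} applies. Otherwise Lemma~\ref{lemstop}
applies with $t=0$, since the special member has size at most
$N_d(k)\leq\frac12N_d(n)$.
\end{proof}

\section{Application to Generalized Principal Component Analysis}
In Generalized Principal Component Analysis one is given data points on an
unknown subspace arrangement, and wants to find the subspaces \cite{VMS}.
With enough points, the value $h_I(d)$ can be computed by linear algebra in
$K[V]_d$. This is only practical for small $d$. In \cite[\S7]{D} the
dimensions $n_i$ of a transversal arrangement are recovered from the values
in degrees $m,\dots,m+n-1$. For general arrangements in our range, much
lower degrees suffice, and $m$ need not be known.
\begin{proposition}
Assume the hypothesis of Theorem~\ref{thmlinear} or Theorem~\ref{thmcubic},
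and let $d_0$ be the least degree with $I_{d_0}\neq0$. Then
$d_0\leq n\,m^{1/(n-k)}$. The values $h_I(d)$ for $d_0\leq d<d_0+k$
determine $m$ and, up to order, $n_1,\dots,n_m$.
\end{proposition}
\begin{proof}
We have
$$
\frac{N_d(n)}{N_d(k)}=\prod_{j=k}^{n-1}\frac{j+d}{j}\geq(1+d/n)^{n-k}.
$$
This exceeds $m$ for $d=\lfloor n\,m^{1/(n-k)}\rfloor$, which gives the
bound on $d_0$. Let $m_j$ be the number of subspaces of dimension $j$. For
$d\geq d_0$ we have $h_I(d)>0$, so the theorems give
$$
N_d(n)-h_I(d)=\sum_{j=1}^km_j\binom{d+j-1}{j-1}.
$$
The right side is a polynomial in $d$ of degree less than $k$, so $k$ values
determine it. The $j$-th binomial coefficient has degree $j-1$ in $d$. Hence
the polynomial determines $m_1,\dots,m_k$.
\end{proof}

\end{document}
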